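# Morse functions are asymptotically ordinary, and a counterexample to Wan's limit conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a convenient nondegenerate polynomial or Laurent polynomial in any number of variables over a finite field of characteristic $p$. We prove that if $f$ has nondegenerate critical points and distinct critical values, then the Newton polygon of its $L$-function is within $C/p$ of the Hodge polygon. The constant $C$ depends only on the Newton polytope. This proves Wan's two limit conjectures for the full family of any convenient polytope, including every polytope with the origin in its interior. We also show that both conjectures are false for general polytopes, by an explicit four-dimensional example.

## 1. Introduction

### 1.1. The problem

Let $\Delta\subset\mathbb R^n$ be an $n$-dimensional lattice polytope containing $0$, and put $S=\mathbb R_{\ge0}\Delta\cap\mathbb Z^n$. The weight of $u\in S$ is $w(u)=\min\{t\ge0:u\in t\Delta\}$. Fix $D\ge 1$ with $w(S)\subset D^{-1}\mathbb Z$.

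A Laurent polynomial $f=\sum a_jx^j$ has *Newton polytope* $\Delta$ if $\Delta$ is the convex hull of $0$ and the exponents of $f$. It is *nondegenerate* if, for each face $\delta\not\ni0$, the polynomial $f_\delta=\sum_{j\in\delta}a_jx^j$ has no critical point in $\mathbb G_m^n$. For a function $f$ on a variety $X/\mathbb F_q$, put
$$L(X,f,T)=\exp\Big(\sum_{m\ge1}\frac{T^m}{m}\sum_{x\in X(\mathbb F_{q^m})}\zeta_p^{\operatorname{Tr}_{\mathbb F_{q^m}/\mathbb F_p}f(x)}\Big).$$

For nondegenerate $f$, Adolphson and Sperber [AS89] proved that $L(\mathbb G_m^n,f,T)^{(-1)^{n-1}}$ is a polynomial (see also [DL]). Its $q$-adic Newton polygon $\mathrm{NP}^*(f)$ lies on or above the Hodge polygon $\mathrm{HP}^*(\Delta)$ and has the same endpoints. The slopes of $\mathrm{HP}^*(\Delta)$ are the exponents, with multiplicity, in
$$h_\Delta(t)=(1-t)^n\sum_{u\in S}t^{w(u)}.$$
In [AS09] they sharpened the bound when the exponents of $f$ span a lattice of index divisible by $p$.

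The basic question is how close the Hodge bound is to the truth. Let $\mathrm{GNP}(\Delta,p)$ be the generic, hence lowest, value of $\mathrm{NP}^*(f)$ in characteristic $p$. Wan [W93, W04] showed that it equals $\mathrm{HP}^*(\Delta)$ for large $p\equiv1$ modulo a suitable integer. For the remaining primes he made two conjectures.

**Conjecture I** ([W04, Conjecture 1.11]). *If $\Delta\cap\mathbb Z^n$ generates all but finitely many elements of the monoid $S$, then $\mathrm{GNP}(\Delta,p)\to\mathrm{HP}^*(\Delta)$ as $p\to\infty$.*

**Conjecture II** ([W04, Conjecture 1.12]). *Suppose $J\subset\Delta\cap\mathbb Z^n$ contains the nonzero vertices and generates all but finitely many elements of $S$. Then the space of Laurent polynomials with exponents in $J$ has a dense open subset $U$, defined over $\mathbb Q$, such that $\mathrm{NP}^*(f\bmod\mathfrak p)\to\mathrm{HP}^*(\Delta)$ for all $f\in U(\overline{\mathbb Q})$.*

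### 1.2. Previous work

- For $n=1$ and the full family, both conjectures are theorems of Zhu [Z03, Z04] and Li–Zhu [LZ].
- Blache [Bl] used the Künneth formula to deduce Conjecture I for free sums of intervals and some related polytopes. He also obtained Conjecture II for certain subfamilies.
- Wei [We] treated $x^d+y+t/(xy)$, assuming that certain determinants do not vanish.
- Ren [Re] proved, for every $\Delta$, that the generic slopes corresponding to Hodge slopes $<1$ converge. When $n=2$ and $0$ is interior, duality then gives all slopes.

The preprint [Z12] states Conjecture I as a theorem (Theorem 1.10), together with a form of Conjecture II for polytopes with simplicial facets. Theorem C below contradicts these statements. We do not use that preprint.

### 1.3. Results

Call $\Delta$ *convenient* if $\mathbb R_{\ge0}\Delta=\mathbb R^b\times\mathbb R_{\ge0}^{n-b}$ for some $b$. The case $b=n$ means that $0$ is interior. The case $b=0$ is that of polynomials containing a pure power of each variable. The natural domain of $f$ is then
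$$X=\mathbb G_m^b\times\mathbb A^{n-b}.$$
For $\tau\subset\{b+1,\dots,n\}$, define $X_\tau\subset X$ and $\Delta_\tau\subset\Delta$ by setting the coordinates in $\tau$ equal to zero. Write
$$P_\Delta(t)=\sum_\tau(-1)^{|\tau|}h_{\Delta_\tau}(t)=\sum_{i=1}^Nt^{w_i},\qquad w_1\le\dots\le w_N,$$
and let $\mathrm{HP}(\Delta)$ be the polygon with slopes $w_i$. For nondegenerate $f$, the function $L(X,f,T)^{(-1)^{n-1}}$ is a polynomial of degree $N$ ([AS89], [AS09, Theorem 4.20]). Let $\mathrm{NP}(f)$ be its $q$-adic Newton polygon.

Call $f$ *Morse* if its geometric critical points on $X$ have nonzero Hessian and pairwise distinct critical values.

**Theorem A.** *Let $\Delta$ be convenient. There is a constant $C(\Delta)$ such that, for every prime $p$, every power $q$ of $p$, and every nondegenerate Morse $f$ over $\mathbb F_q$ with Newton polytope $\Delta$,*
$$|\mathrm{NP}(f)(x)-\mathrm{HP}(\Delta)(x)|\le \frac{C(\Delta)}{p}\qquad(0\le x\le N).$$

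The theorem controls all slopes of each individual $f$, with no congruence condition on $p$. Distinctness of the critical values cannot be dropped, as Dickson polynomials show [OY].

**Corollary B.** *Let $\Delta$ be convenient.*

1. *If $f$ is nondegenerate and Morse over a number field, with Newton polytope $\Delta$, then $\mathrm{NP}(f\bmod\mathfrak p)=\mathrm{HP}(\Delta)+O(1/p)$.*
2. *Conjecture II holds, with error $O(1/p)$, for every $J$ that generates $S$. Under Wan's hypothesis this condition is automatic if $b>0$ or if $J=\Delta\cap\mathbb Z^n$.*
3. *Conjecture I holds for $\Delta$, with error $O(1/p)$.*
4. *Let $f\in\overline{\mathbb Q}[x_1,\dots,x_n]$ have degree $d\ge2$ and smooth leading form. For all linear forms $\lambda$ over $\overline{\mathbb Q}$ outside a proper closed set, the Newton polygons of $f+\lambda$ on $\mathbb A^n$ converge to the polygon with slopes $(i_1+\dots+i_n)/d$, $1\le i_j\le d-1$.*

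In (4) the limit is over all primes, including those at which the hypersurface at infinity is supersingular.

**Theorem C.** *Let $\Delta\subset\mathbb R^4$ be the Newton polytope of*
$$f=a_1x_1+a_2x_2+a_3\frac{x_4^6}{x_1x_2x_3}+a_4\frac{x_3^2}{x_4}+a_5x_3+a_6x_4,\qquad a_1a_2a_3a_4\ne0.\tag{1}$$
*Then $\Delta$ is a simplex whose lattice points generate $S$. For every odd prime $p$ that is a quadratic nonresidue modulo $11$,*
$$\mathrm{GNP}(\Delta,p)(6)\ge\mathrm{HP}^*(\Delta)(6)+\tfrac1{11}.$$
*Hence Conjectures I and II are false in general.*

We do not make $C(\Delta)$ explicit, and we do not classify the non-convenient polytopes for which the conjectures hold.

### 1.4. Method

We replace Dwork's uniformizer by a variable $z$. The distance between the two polygons becomes the order of vanishing at $z=0$ of a power series in characteristic $p$, divided by $p-1$. To high order, this series satisfies a differential equation coming from characteristic zero. We bound its order independently of $p$, in the spirit of Shidlovskii's lemma.

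The difficulty is that the differential module may be reducible, so the solution could vanish on the summand we need. We exclude this by stationary phase modulo $p$ and the greedy algorithm for matroids. No differential Galois group has to be computed.

The comparison in §3 between twisted de Rham cohomology and the Jacobian module is an explicit relative of the Ogus–Vologodsky proof of the Barannikov–Kontsevich theorem [OV].

## 2. Preparations in characteristic zero

In §§2–5 the polytope $\Delta$ is convenient and $N\ge1$. A constant term in $f$ affects neither the slopes nor the Morse condition, so we assume there is none.

### 2.1. Bases

Let $\Omega^\bullet$ be the complex of regular forms on $X$. It is spanned by the forms $x^u\bigwedge_{i\in I}d\log x_i$ with $u\in S$ and $u_i>0$ for all $i\in I$ with $i>b$. Give such a form the weight $w(u)$. Then $d$ preserves weights, and $df\wedge$ raises them by at most $1$. Write $d\log x=\bigwedge_{i=1}^n d\log x_i$.

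**Lemma 1.** *For nondegenerate $f$ over a field, the graded complex $(\operatorname{gr}\Omega^\bullet,df\wedge)$ has cohomology only in degree $n$, with Poincaré polynomial $P_\Delta$. Moreover $0\le w_i\le n$ and $\sum w_i=nN/2$.*

*Proof.* First allow logarithmic poles along the coordinate hyperplanes. The graded complex is then the Koszul complex of the $x_i\partial f/\partial x_i$. By Kouchnirenko's theorem ([Ko], [AS89, §2]) it has cohomology only in top degree, with Poincaré polynomial $h_\Delta$. The same holds on each $X_\tau$. The first assertion follows from the residue resolution
$$0\to\Omega^\bullet\to\Omega_X^\bullet(\log)\to\bigoplus_{|\tau|=1}\Omega^{\bullet-1}_{X_\tau}(\log)\to\bigoplus_{|\tau|=2}\Omega^{\bullet-2}_{X_\tau}(\log)\to\cdots.$$

Let $S_\tau^\circ$ be the set of lattice points in the relative interior of the cone of $\Delta_\tau$. Computing the Euler characteristic of $\operatorname{gr}\Omega^\bullet$ directly gives
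$$P_\Delta(t)=\sum_\tau(-t)^{|\tau|}(1-t)^{n-|\tau|}\sum_{u\in S^\circ_\tau}t^{w(u)}.$$
Stanley's reciprocity theorem [St], applied to the cones over the faces not containing $0$, gives
$$(1-t)^{n-|\tau|}\sum_{u\in S_\tau^\circ}t^{w(u)}=t^{n-|\tau|}h_{\Delta_\tau}(1/t).$$
Thus $P_\Delta(t)=t^nP_\Delta(1/t)$. ∎

Choose monomial forms $\omega_i=x^{v_i}d\log x$ of weight $w_i$ that give a basis of this cohomology.

Suppose $f$ is defined over a noetherian ring $R$. Suppose also that on every fibre $f$ is nondegenerate with polytope $\Delta$ and the $\omega_i$ are such a basis. Replace $\Omega^n$ by its quotient by the span of the $\omega_i$. Each graded piece of the resulting complex is a bounded complex of finite free modules that is exact on all fibres, hence split exact. Induction on the weight gives two consequences, both compatible with base change.

- The module $V=\Omega^n/df\wedge\Omega^{n-1}$ is free on the $\omega_i$. A form of weight $w$ is, in $V$, a combination of the $\omega_i$ with $w_i\le w$.
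- The module $H=\Omega^n[z^{\pm1}]/(d+z\,df\wedge)\Omega^{n-1}[z^{\pm1}]$ is free over $R[z^{\pm1}]$ on the $\omega_i$.

Put $\partial=z\,d/dz$. The module $H$ carries the connection $\nabla=\partial+zf$.

### 2.2. Semisimplicity

**Lemma 2.** *For nondegenerate $f$ over $\mathbb C$, the connection $H$ and its exterior powers are semisimple.*

*Proof.* The cone defining the toric variety $X$ is a smooth cone of the normal fan of $\Delta$. Refine that fan to a smooth projective fan without subdividing this cone. We obtain a compactification $\overline X\supset X$.

In a toric chart with coordinates $t_i$ we have $f=g/\prod t_i^{e_i}$, where $g$ is a polynomial and $e_i\ge0$. The exponent $e_i$ is positive exactly when $t_i=0$ lies in $\overline X\setminus X$. On a torus orbit outside $X$, the function $g$ restricts to a monomial times some $f_\delta$ with $0\notin\delta$. By nondegeneracy, its zero scheme on that orbit is smooth.

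Let $Z\subset\overline X\times\mathbb A^1_s$ be defined by $g=s\prod t_i^{e_i}$. At a point of $Z\setminus X$, this equation can be solved for one of the coordinates along the orbit. Hence $Z$ is smooth and $s:Z\to\mathbb A^1$ is a projective extension of $f$. Also, $Z\setminus X$ is a simple normal crossing divisor all of whose closed strata are smooth and proper over $\mathbb A^1$.

The connection $H$ is the restriction to $z\neq0$ of the Fourier transform of the Gauss–Manin module $\mathcal H^0f_+\mathcal O_X$. The $\mathcal D$-module $\mathcal O_Z(*(Z\setminus X))/\mathcal O_Z$ is a successive extension of direct images of structure sheaves of the strata. The Gauss–Manin modules of the strata are regular connections on $\mathbb A^1$, hence constant. Their Fourier transforms are therefore supported at $z=0$.

So we may replace $\mathcal H^0f_+\mathcal O_X$ by $\mathcal H^0s_+\mathcal O_Z$, which is semisimple by the decomposition theorem [BBD]. Fourier transform and restriction to an open set preserve semisimplicity. Finally, tensor products of semisimple connections are semisimple in characteristic zero, by Chevalley's theorem. ∎

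### 2.3. Data attached to a Morse function

Fix a nondegenerate Morse $f$ over $\mathbb C$. Since $\dim V=N$, it has $N$ critical points $c$. Put $s_c=f(c)$. We evaluate $n$-forms at points by means of the volume form $x_{b+1}\cdots x_n\,d\log x$. The matrix $M=(\omega_j(c))_{c,j}$ is invertible.

Call $r\in\{1,\dots,N\}$ a *break* if $r=N$ or $w_r<w_{r+1}$. Fix a break $r$. The letters $A,B$ denote $r$-subsets of $\{1,\dots,N\}$. Put
$$\omega_A=\bigwedge_{i\in A}\omega_i,\qquad w_A=\sum_{i\in A}w_i,\qquad A_0=\{1,\dots,r\},\qquad \ell=\omega_{A_0},\qquad W=w_{A_0}.$$
Then $0\le w_A\le nN$ for all $A$, and
$$w_A\ge W+1/D\qquad(A\ne A_0).\tag{2}$$

By Lemma 2 there is a horizontal projector $e$ from $\bigwedge^rH$ onto the subconnection generated by $\ell$. Thus
$$e\nabla=\nabla e,\qquad e\ell=\ell,\qquad e\,\omega_B=\sum_{i=0}^{i_1}b_{Bi}(z)\nabla^i\ell\tag{3}$$
for some $i_1$ and some $b_{Bi}\in\mathbb C[z^{\pm1}]$. Let $C_0$ bound the absolute values of all exponents of $z$ occurring in $e$, in the $b_{Bi}$, and in the coordinates of $\nabla^i\ell$ for $i\le i_1$. We take one $C_0$ for all breaks.

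For an $r$-set $I$ of critical points, put
$$s_I=\sum_{c\in I}s_c,\qquad m_I=\det(\omega_j(c))_{c\in I,\ j\le r}.$$

**Lemma 3.** *There is a set $I_0$ with $m_{I_0}\ne0$ such that $s_I\ne s_{I_0}$ for every other $I$ with $m_I\neq0$.*

*Proof.* The sets $I$ with $m_I\ne0$ are the bases of a matroid. Choose an $\mathbb R$-linear map $\mathbb C\to\mathbb R$ taking distinct values on the $s_c$. A matroid with distinct real weights has a unique basis of greatest total weight. Take it to be $I_0$. ∎

This is the only place where distinctness of the critical values is used.

Now choose a finitely generated ring $R\subset\mathbb C$ over which $f$, its critical points, and the identities (3) for all breaks are defined. After localizing, we may assume:

- $R$ is smooth over $\mathbb Z$, and the fibrewise hypotheses of §2.1 hold;
- $2D$, $\det M$, the Hessians, all nonzero $m_I$, and all nonzero $s_I-s_{I'}$ are units.

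Until §5.2, fix a homomorphism $R\to\mathbb F_q$, with $q=p^a$. "Large $p$" means large in terms of $n,N,D,C_0$ only.

By smoothness, the homomorphism lifts to the Witt ring $\mathbb Z_q$. Fix a lift, and use the same letters for the images of our data in $\mathbb Z_q$ and in $\mathbb F_q$. Let $\sigma$ be the Frobenius automorphism, and let $k=\overline{\mathbb F}_q$. By the choice of $R$,
$$s_I\equiv s_{I'}\pmod p\quad\Longrightarrow\quad s_I=s_{I'}\ \text{ in }\mathbb Z_q.\tag{4}$$

## 3. Stationary phase modulo $p$

For $\alpha\in\mathbb Z_q$, the Artin–Hasse series
$$\mathrm{AH}_\alpha(y)=\exp\Big(\sum_{l\ge0}\sigma^l(\alpha)\,y^{p^l}/p^l\Big)$$
lies in $\mathbb Z_q[[y]]$ by Dwork's lemma. It satisfies $\mathrm{AH}_{\alpha+\beta}=\mathrm{AH}_\alpha\mathrm{AH}_\beta$. Put
$$E(z,x)=\prod_j\mathrm{AH}_{a_j}(zx^j)=\sum_{u\in S}F_u(z)x^u,$$
and $F_u=0$ for $u\notin S$. Each coefficient of $E$ as a series in $z$ is a regular function on $X$, and $\operatorname{ord}_zF_u\ge w(u)$.

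**Lemma 4.** *For each critical point $c$, we have $E(z,c)\equiv\mathrm{AH}_{s_c}(z)\pmod{(p,z^{p^2})}$.*

*Proof.* Modulo $z^{p^2}$, the logarithm of the quotient of the two sides is
$$z^p\big(f^\sigma(c^p)-f^\sigma(\sigma c)\big)/p.$$
We have $c^p\equiv\sigma c\pmod p$, and $\sigma c$ is a critical point of $f^\sigma$. So the difference in parentheses is divisible by $p^2$. ∎

For the rest of §3 and in §4 we work over $k$. Let $\psi$ be the linear operator that sends $x^u$ to $x^{u/p}$ if $p\mid u$, and to $0$ otherwise. It acts on forms through their coefficients in the $d\log$ basis. On $n$-forms it is the relative Cartier operator. Let $V^\sigma$ be the module $V$ for $f^\sigma$, and define
$$\Psi(\omega)=[\psi(E\omega)]\in V^\sigma((z)),\qquad\omega\in\Omega^n[z^{\pm1}].$$

**Lemma 5.** *The map $\Psi$ factors through $H$, and*
$$\partial\Psi(\omega)=\Psi(\nabla\omega)+\sum_{l\ge1}z^{p^l}(f^\sigma)^{p^{l-1}}\Psi(\omega).\tag{5}$$
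*Its matrix in the bases $(\omega_i)$ has the form*
$$\Psi_{ij}=z^{pw_i-w_j}Y_{ij},\qquad Y_{ij}\in k[[z^{1/D}]].\tag{6}$$

*Proof.* Put $f_i=x_i\,\partial f/\partial x_i$. In characteristic $p$,
$$\frac{dE}{E}=z\,df+\sum_{l\ge1}\sum_iz^{p^l}f_i^{p^l}d\log x_i,\qquad\frac{\partial E}{E}=\sum_{l\ge0}z^{p^l}f^{p^l}.\tag{7}$$
The operator $\psi$ kills exact $n$-forms and satisfies $\psi(g^p\omega)=g^\sigma\psi(\omega)$.

Let $\eta$ be a regular monomial $(n-1)$-form, and let $d\log x_i$ be its missing factor. Then
$$\psi\big(E(d+z\,df\wedge)\eta\big)=-\sum_{l\ge1}z^{p^l}(f_i^\sigma)^{p^{l-1}-1}\,df^\sigma\wedge\psi(E\eta).$$
The form $\psi(E\eta)$ is regular, so the right side vanishes in $V^\sigma((z))$. Thus $\Psi$ factors through $H$. The second formula of (7) gives (5).

Let $\rho_{iu}$ be the $\omega_i$-coordinate of $x^ud\log x$ in $V^\sigma$. It vanishes unless $w(u)\ge w_i$. We have
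$$\Psi_{ij}=\sum_u\rho_{iu}F_{pu-v_j}(z),\qquad\operatorname{ord}_zF_{pu-v_j}\ge pw(u)-w_j,\tag{8}$$
which proves (6). ∎

Put $m=n(p-1)/2$. Let $K$ be the diagonal matrix with entries $E(z,c)$, which are units of $k[[z]]$. The matrix $M^\sigma$ evaluates elements of $V^\sigma$ at the critical points $c^p$ of $f^\sigma$. Define $P$ by
$$M^\sigma\Psi=KP.\tag{9}$$

**Proposition 6.**

1. *The entries of $P$ are polynomials in $z$ of degree at most $m$. The coefficient of $z^m$ in $P$ is $\operatorname{diag}(\kappa_c)M$, with all $\kappa_c\in k^\times$.*
2. *We have $U:=z^{-m}P\in\mathrm{GL}_N(k[z^{-1}])$ and $Y\in\mathrm{GL}_N(k[[z^{1/D}]])$.*
3. *We have $P\circ\nabla=(\partial+z\operatorname{diag}(s_c))\circ P$.*

*Proof.* (1) Choose formal coordinates $y$ at $c$ with $f=s_c+\frac12\sum y_i^2$. The Cartier operator does not depend on coordinates. So, up to a fixed nonzero factor, $\psi(E\omega)(c^p)$ is the coefficient of $(y_1\cdots y_n)^{p-1}dy_1\cdots dy_n$ in $E\omega$.

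We may therefore compute in $k[y]/(y_1^p,\dots,y_n^p)$. In this ring the terms
$$f_i^{p^l}d\log x_i=(\partial f/\partial x_i)^{p^l}x_i^{p^l-1}dx_i\qquad(l\ge1)$$
vanish, so (7) becomes $dE=zE\,df$. The series
$$Q=\prod_{i=1}^n\ \sum_{j=0}^{(p-1)/2}\frac{(zy_i^2/2)^j}{j!}$$
satisfies the same equation. Only constants in this ring are killed by all $\partial/\partial y_i$. Hence $E=E(z,c)\,Q$ there.

The coefficient of $(y_1\cdots y_n)^{p-1}$ in $Q\cdot g(y)$ is a polynomial in $z$ of degree at most $m$. Its $z^m$-coefficient is a fixed nonzero multiple of $g(0)$. This proves (1).

(2) By (1), $\det P$ has degree exactly $mN$. By (6), (9) and Lemma 1,
$$\operatorname{ord}_z\det P=(p-1)\sum w_i+\operatorname{ord}_z\det Y=mN+\operatorname{ord}_z\det Y.$$
So $\det Y$ is a unit and $\det P$ is a constant multiple of $z^{mN}$.

(3) Evaluate (5) at $c^p$, and use the second formula of (7) at $c$. ∎

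## 4. The zero estimate

**Proposition 7.** *For large $p$ and every break $r$,*
$$\delta_r:=\operatorname{ord}_z\det(Y_{ij})_{i,j\le r}\le C_0+nN.$$

*Proof.* Boldface letters denote $r$-th exterior powers of matrices. The order of a matrix or vector is the least order of its entries.

*Step 1: the projector in the basis of critical points.* Put
$$\tilde e=\mathbf Pe\mathbf P^{-1}=\mathbf Ue\mathbf U^{-1}.$$
By Proposition 6(2), its entries are Laurent polynomials in $z$ of degree at most $C_0$. Since $U$ has order at least $-m$ and $U^{-1}$ has order at least $-(N-1)m$, for large $p$ we also have
$$\operatorname{ord}_z\tilde e\ge-N^2m-C_0\ge1-p^2.\tag{10}$$

By (3) and Proposition 6(3),
$$\partial\tilde e_{II'}+z(s_I-s_{I'})\tilde e_{II'}=0.$$
The term of top degree shows that
$$\tilde e_{II'}=0\quad\text{unless }s_I=s_{I'}.\tag{11}$$
It follows that $\partial\tilde e=0$. Since $C_0<p$, the entries of $\tilde e$ lie in $k[z^{-p}]$.

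Because $e\ell=\ell$, the matrix $\tilde e$ fixes $\mathbf U\ell$. At $z=\infty$, this says that $\tilde e(\infty)$ fixes the vector $(m_I\prod_{c\in I}\kappa_c)_I$. Take the $I_0$-coordinate. By (11) and Lemma 3 only one term contributes, so
$$\tilde e(\infty)_{I_0I_0}=1.\tag{12}$$

*Step 2: the projector on the Jacobian side.* Put $e'=(\mathbf M^\sigma)^{-1}\tilde e\,\mathbf M^\sigma$. Its entries also lie in $k[z^{-p}]$.

By Lemma 4, the $I$-th diagonal entry of $\mathbf K$ is congruent to $\mathrm{AH}_{s_I}(z)$ modulo $z^{p^2}$. By (4), (10) and (11), we get $\mathbf K\tilde e\mathbf K^{-1}=\tilde e+O(z)$. Then (9) gives
$$\boldsymbol\Psi e\boldsymbol\Psi^{-1}=e'+O(z).\tag{13}$$
By (6) and the invertibility of $Y$,
$$\operatorname{ord}_z\boldsymbol\Psi_{AB}\ge pw_A-w_B,\qquad\operatorname{ord}_z(\boldsymbol\Psi^{-1})_{BA_0}\ge w_B-pW.\tag{14}$$
So the $(A,A_0)$-entry of the left side of (13) has order at least $p(w_A-W)-nN-C_0$.

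For $A\ne A_0$ and large $p$, this bound is positive by (2). An element of $k[z^{-p}]$ of positive order is zero, so $e'_{AA_0}=0$. For $A=A_0$ the bound exceeds $-p$, so $e'_{A_0A_0}$ is a constant $\mu$. Thus $e'\ell=\mu\ell$.

It follows that $\mathbf M^\sigma\ell=(m_I^p)_I$ is an eigenvector of $\tilde e(\infty)$ with eigenvalue $\mu$. This vector has the same support as the one in Step 1. Taking its $I_0$-coordinate and using (12), we find $\mu=1$. Therefore
$$(\boldsymbol\Psi e\boldsymbol\Psi^{-1})_{A_0A_0}=1+O(z).\tag{15}$$

*Step 3: differentiation.* For $\xi\in\bigwedge^rH$, let $h(\xi)$ be $z^{-pW}$ times the $A_0$-coordinate of $\boldsymbol\Psi\xi$. The map $h$ is $k[z^{\pm1}]$-linear, and
$$h(\ell)=z^{-W}\det(Y_{ij})_{i,j\le r}.$$

The left side of (15) equals $\sum_Bh(e\omega_B)\cdot z^{pW}(\boldsymbol\Psi^{-1})_{BA_0}$. The second factors have nonnegative order by (14). Hence $\operatorname{ord}_zh(e\omega_B)\le0$ for some $B$. By (3),
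$$\operatorname{ord}_zh(\nabla^i\ell)\le C_0\quad\text{for some }i\le i_1.\tag{16}$$

Since $p\nmid D$, the derivation $\partial$ extends to $k((z^{1/D}))$. It kills $z^{-pW}$ and never lowers orders. The multiplier in the last term of (5) has order at least $p$, and $\boldsymbol\Psi$ has order at least $pW-nN$. So (5) gives
$$\partial h(\xi)=h(\nabla\xi)+O(z^{p-nN+\operatorname{ord}_z\xi}).$$
By induction, for $i\le i_1$,
$$h(\nabla^i\ell)=\partial^ih(\ell)+O(z^{p-nN-C_0}).$$
If $p>nN+2C_0$, then (16) forces $\operatorname{ord}_zh(\ell)\le C_0$. Hence $\delta_r\le C_0+W\le C_0+nN$. ∎

## 5. Proofs of Theorem A and Corollary B

### 5.1. The Frobenius matrix

We recall the Dwork cohomology of [AS89]. Normalize $\operatorname{ord}_pp=1$. Let $\gamma$ be a root of $\sum_{i\ge0} t^{p^i}/p^i$ of valuation $1/(p-1)$. Put $\mathcal O=\mathbb Z_q[\gamma^{1/D}]$, and let $\sigma$ fix $\gamma^{1/D}$. Let $\mathcal B^\bullet$ be the $p$-adic completion of the $\mathcal O$-span of the forms $\gamma^{w}\eta$, where $\eta$ is a regular monomial form of weight $w$. Set
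$$\gamma_l=\sum_{i\le l}\gamma^{p^i}/p^i,\qquad G_f=\sum_{l\ge0}\gamma_lf^{\sigma^l}(x^{p^l}),\qquad\mathcal H_f=\big(\mathcal B^n/(d+dG_f\wedge)\mathcal B^{n-1}\big)\otimes\mathbb Q.$$
We have $\operatorname{ord}_p(\gamma_l/\gamma^{p^l})=p^l-l-1$. Hence $G_f\in\mathcal B^0$ and
$$dG_f\equiv\gamma\,df\pmod{p^{p-1}\mathcal B^1}.\tag{17}$$

The operator $\psi\circ E(\gamma,x)$ induces a linear map $\Phi:\mathcal H_f\to\mathcal H_{f^\sigma}$ of $N$-dimensional spaces, and
$$L(X,f,T)^{(-1)^{n-1}}=\det\big(1-T\,\Phi^{\sigma^{a-1}}\cdots\Phi^\sigma\Phi\big).\tag{18}$$
For the Teichmüller lift $\hat f$, this is [AS89] and the proof of [AS09, Theorem 4.20]. Our lift has the form $f=\hat f+pg$. Multiplication by the unit $\exp(pG_g)$ of $\mathcal B^0$ identifies the complexes for the two lifts. Together with its $\sigma$-conjugates, it also identifies their Frobenius maps. So (18) holds for our lift.

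**Lemma 8.** *For large $p$, the forms $\gamma^{w_i}\omega_i$ are a basis of each $\mathcal H_{f^{\sigma^l}}$. In this basis, $\Phi_{ij}=\gamma^{(p-1)w_i}Y'_{ij}$ with $Y'_{ij}\in\mathcal O$. Under the isomorphism*
$$\mathcal O/(\gamma^{(p-1)/D})\cong\mathbb F_q[z^{1/D}]/(z^{(p-1)/D}),\qquad\gamma^{1/D}\mapsto z^{1/D},$$
*the element $Y'_{ij}$ corresponds to $Y_{ij}$.*

*Proof.* Let $x^ud\log x$ be regular, and put $w=w(u)$. By §2.1 over $\mathbb Z_q$,
$$x^ud\log x=\sum_{w_i=w}\tilde\rho_{iu}\omega_i+df^\sigma\wedge\eta+(\text{terms of lower weight}),$$
where $\tilde\rho_{iu}$ lifts $\rho_{iu}$ and $\eta$ has weight $w-1$. Multiply by $\gamma^w$ and use
$$\gamma^wdf^\sigma\wedge\eta=(d+\gamma\,df^\sigma\wedge)(\gamma^{w-1}\eta)-\gamma^{w-1}d\eta.$$
Induction on $w$, followed by successive approximation using (17), gives
$$\gamma^{w(u)}x^ud\log x=\sum_ir_{iu}\,\gamma^{w_i}\omega_i\quad\text{in }\mathcal H_{f^\sigma},\qquad r_{iu}\in\mathcal O.$$
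Here $r_{iu}\equiv\tilde\rho_{iu}\pmod{p^{p-1}}$ if $w_i=w(u)$, and $r_{iu}\equiv0\pmod{p^{p-1}}$ if $w_i>w(u)$.

The primitives used lie in $\mathcal B^{n-1}$, so this reduction extends to convergent sums. The $N$ forms therefore span $\mathcal H_{f^\sigma}$ and are a basis. The same holds for all conjugates. Now
$$\Phi_{ij}=\sum_ur_{iu}\,\gamma^{w_j-w(u)}F_{pu-v_j}(\gamma).$$
The term indexed by $u$ has valuation at least $w(u)$. If $w(u)<w_i$, it has valuation at least $p-1\ge n+1$. So every term with $w(u)\ne w_i$ has valuation at least $w_i+1/D$.

In (8), the terms with $w(u)\neq w_i$ contribute $O(z^{p/D})$ to $Y_{ij}$. The remaining terms of the two sums correspond. ∎

The divisibility of the rows of $\Phi$ gives $\mathrm{NP}(f)\ge\mathrm{HP}(\Delta)$. For the upper bound we use a standard dominant-term argument (compare [Z04] and [Re, §2]).

Let $r$ be a break and put $\varepsilon=\delta_r/(p-1)$. By Proposition 7, $\varepsilon<1/(2D)$ for large $p$. By Lemma 8, row $A$ of $\bigwedge^r\Phi$ has valuation at least $w_A$, and the $(A_0,A_0)$-entry has valuation exactly $W+\varepsilon$.

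Up to sign, the coefficient of $T^r$ in (18) is the trace of a product of $a$ conjugates of $\bigwedge^r\Phi$. Expand this trace as a sum over cyclic sequences of $a$ indices. The constant sequence $A_0$ contributes a term of valuation $a(W+\varepsilon)$.

A sequence with $t\ge1$ indices different from $A_0$ uses the $(A_0,A_0)$-entry at least $a-2t$ times. By (2), its term has valuation at least
$$aW+t/D+(a-2t)\varepsilon>a(W+\varepsilon).$$
So the coefficient of $T^r$ has $q$-adic valuation $W+\varepsilon=\mathrm{HP}(\Delta)(r)+\varepsilon$. The Newton polygon is convex, and the Hodge polygon is linear between breaks. Therefore
$$0\le\mathrm{NP}(f)-\mathrm{HP}(\Delta)\le\frac{C_0+nN}{p-1}\tag{19}$$
for every homomorphism $R\to\mathbb F_q$ with $p$ large.

### 5.2. Proof of Theorem A

Let $\mathcal A$ be the affine space over $\mathbb Z$ of coefficients indexed by the nonzero lattice points of $\Delta$. The locus $\mathcal U\subset\mathcal A$ where $f$ has polytope $\Delta$, is nondegenerate and is Morse is constructible.

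We show by noetherian induction that, for each closed $\mathcal Z\subset\mathcal A$, one constant works for all closed points of $\mathcal U\cap \mathcal Z$. We may take $\mathcal Z$ integral, and it suffices to treat a dense open subset of $\mathcal Z$.

All slopes lie in $[0,n]$. So any finite set of primes can be absorbed into the constant, and we may assume that the function field of $\mathcal Z$ has characteristic zero. If the generic point of $\mathcal Z$ is not in $\mathcal U$, then a dense open subset of $\mathcal Z$ misses $\mathcal U$.

Otherwise, embed the function field in $\mathbb C$ and apply §2.3 to the generic member $f$. The image of $\operatorname{Spec}R\to \mathcal Z$ contains a dense open set. Each closed point of that set lifts to a closed point of $\operatorname{Spec}R$. Newton polygons do not change under extension of the finite field, so (19) gives the required bound. ∎

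### 5.3. Proof of Corollary B

Part (1) holds because nondegeneracy and the Morse property persist modulo almost all primes. For the rest we use a standard fact.

**Lemma 9.** *In characteristic zero, let $f_0$ be a regular function on $X$, and let the finite set $J$ generate $S$. Then $f_a=f_0+\sum_{j\in J}a_jx^j$ is Morse for general $a$.*

*Proof.* The monomials $x^j$ embed $X$ in affine space. So $\{(a,x):df_a(x)=0\}$ is an affine bundle over $X$, smooth of total dimension $|J|$. Over a dense open set of parameters it is finite étale, and there the critical points are nondegenerate.

For a local branch $c(a)$ of critical points, $\partial f_a(c(a))/\partial a_j=c(a)^j$. Hence distinct branches have distinct critical-value functions. ∎

(2) The set $J\cap\Delta_\tau$ generates the monoid of $X_\tau$. So on a dense open set defined over $\mathbb Q$, the polynomial $f$ is nondegenerate and every restriction $f|_{X_\tau}$ is Morse. Inclusion–exclusion gives
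$$L(\mathbb G_m^n,f,T)^{(-1)^{n-1}}=\prod_\tau L(X_\tau,f,T)^{(-1)^{\dim X_\tau-1}},\qquad h_\Delta=\sum_\tau P_{\Delta_\tau}.$$
Apply (1) to each factor. A factor with $X_\tau$ a point has the single slope $0$.

Now let $S'\subset S$ be a submonoid with finite complement. If $b>0$, then $S'\cap\mathbb Z^b$ is a cofinite submonoid of $\mathbb Z^b$, hence all of $\mathbb Z^b$. The set $S\setminus S'$ is then finite and stable under $\mathbb Z^b$, so it is empty. If $b=0$, then $\Delta$ contains the standard basis vectors, which generate $S$.

(3) This follows from (2), since $\mathrm{HP}^*(\Delta)\le\mathrm{GNP}(\Delta,p)\le\mathrm{NP}^*(f\bmod\mathfrak p)$.

(4) By Bertini's theorem, a linear change of variables makes $f$ nondegenerate with Newton polytope $d$ times the standard simplex. Apply Lemma 9 with $J$ the standard basis, and then (1). ∎

## 6. Proof of Theorem C

### 6.1. The polytope

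Let $v_1,\dots,v_6$ now denote the exponents in (1), in order. Then $|\det(v_1,\dots,v_4)|=11$, and
$$11v_5=v_1+v_2+v_3+6v_4,\qquad11v_6=2v_1+2v_2+2v_3+v_4.$$
So $\Delta$ is the simplex with vertices $0,v_1,\dots,v_4$. The eleven lattice points of the half-open parallelepiped spanned by $v_1,\dots,v_4$ are
$$jv_6\quad(0\le j\le5),\qquad v_5+jv_6\quad(0\le j\le4).\tag{20}$$
Hence $v_1,\dots,v_6$ generate $S$. The Hodge slopes are the weights of the points (20):
$$\tfrac1{11}\,(0,\ 7,\ 9,\ 14,\ 16,\ 21,\ 23,\ 28,\ 30,\ 35,\ 37).\tag{21}$$
In particular, the only lattice points of $\Delta$ are $0,v_1,\dots,v_6$. Up to a constant term, (1) is the general Laurent polynomial with polytope $\Delta$.

The faces not containing $0$ involve only $v_1,\dots,v_4$. So every $f$ in (1) is nondegenerate when $p\ne11$.

The number $2$ does not occur in (21). We show that it is forced to be a Newton slope.

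### 6.2. A forced factor

**Proposition 10.** *Let $q$ be an odd prime power that is a nonresidue modulo $11$. For every $f$ of the form (1) over $\mathbb F_q$, the polynomial $L(\mathbb G_m^4,f,T)^{-1}$ is divisible by $1-q^4T^2$. Moreover, $\mathrm{NP}^*(f)(6)\ge\mathrm{HP}^*(\Delta)(6)+1/11$.*

*Proof.* Let $\mathcal T=\mathbb G_m^4\times\mathbb A^2$ be the parameter space over $\mathbb F_q$, and let $\pi:\mathbb G_m^4\times\mathcal T\to\mathcal T$ be the projection. Let $\mathcal L_f$ be the $l$-adic Artin–Schreier sheaf of the universal $f$, with $l\ne p$.

By [DL, Theorem 1.3], every stalk of $R\pi_!\mathcal L_f$ is concentrated in degree $4$ and has dimension $11$. Put $\mathcal F=R^4\pi_!\mathcal L_f$. Then $\mathcal F[6]$ is perverse [Fu, Theorem 0.3]. A sheaf of perverse origin with constant rank is lisse [Ka], so $\mathcal F$ is lisse. By the trace formula, $L(\mathbb G_m^4,f,T)^{-1}=\det(1-T\,\mathrm{Frob}\mid\mathcal F_f)$.

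*An orthogonal structure.* Every monomial in (1) has odd total degree. So the involution $\iota(x)=-x$ satisfies $\iota^*f=-f$. It lifts to the involution $(x,y)\mapsto(-x,-y)$ of the cover $y^p-y=f(x)$. The formula $(\xi,\eta)\mapsto\operatorname{Tr}(\xi\cup\iota^*\eta)$ therefore defines a pairing
$$\mathcal F\otimes\mathcal F\to\overline{\mathbb Q}_l(-4).$$
It is symmetric because the cohomological degree is even. Its radical is a lisse subsheaf. Let $\mathcal V$ be the quotient by the radical. Then $\mathcal V(2)$ is a lisse orthogonal sheaf.

*The fibres with $a_5=a_6=0$.* Here $f$ is the pullback of $\sum_{i\le4} a_iy_i$ under the isogeny $y_i=x^{v_i}$, whose kernel is $\mu_{11}$. The stalk of $\mathcal F$ splits into eigenspaces $\mathcal F_\chi$, $\chi\in\mathbb Z/11$. By the Künneth formula, each is a tensor product of four Gauss-sum lines.

For $\chi\ne0$, all four multiplicative characters are nontrivial. Indeed, each nonzero point of (20) has four nonintegral coordinates in the basis $v_1,\dots,v_4$. Compactly supported and ordinary cohomology then agree on this eigenspace. As the pairing is $\mu_{11}$-invariant, Poincaré duality shows that $\mathcal F_\chi$ pairs perfectly with $\mathcal F_{-\chi}$ and is orthogonal to the other lines.

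The line $\mathcal F_0$ has weight $0$, so it also pairs trivially with itself. It is therefore the radical, and $\mathcal V$ has rank $10$.

Since $-1$ is a nonresidue modulo $11$, the subspaces
$$\bigoplus_{\chi\text{ a nonzero square}}\mathcal F_\chi\qquad\text{and}\qquad\bigoplus_{\chi\text{ a nonsquare}}\mathcal F_\chi$$
are complementary isotropic subspaces of dimension $5$. At an $\mathbb F_q$-point, Frobenius multiplies the index $\chi$ by $q^{\pm1}$, so it interchanges them. An isometry interchanging two such subspaces has determinant $(-1)^5=-1$.

*All fibres.* The character $\det(\mathcal V(2))$ has order at most $2$. Fix $a_1,\dots,a_4\in\mathbb F_q^\times$. In odd characteristic, the affine plane over $\overline{\mathbb F}_q$ has no connected étale double cover. So this character takes the same value at all $(a_5,a_6)\in\mathbb F_q^2$, namely $-1$.

Thus, at every $\mathbb F_q$-point, $q^{-2}\mathrm{Frob}$ acts on $\mathcal V$ as an element of $\mathrm O_{10}$ of determinant $-1$. Such an element has both $1$ and $-1$ as eigenvalues. This gives the factor $1-q^4T^2$.

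The ten slopes of $\mathcal V$ are symmetric about $2$, so they sum to $20$. The slopes in (21) also sum to $20$, so the remaining Newton slope is $0$. At least two slopes of $\mathcal V$ equal $2$. By symmetry, the sixth and seventh slopes of $\mathrm{NP}^*(f)$ equal $2$. Hence
$$\mathrm{NP}^*(f)(6)=\mathrm{NP}^*(f)(5)+2\ge\mathrm{HP}^*(\Delta)(5)+2=\mathrm{HP}^*(\Delta)(6)+\tfrac1{11}.\qquad∎$$

Now let $p$ be an odd prime that is a nonresidue modulo $11$. By Grothendieck's specialization theorem, $\mathrm{GNP}(\Delta,p)$ is attained on a dense open subset of $\mathcal T$. That subset has a point over $\mathbb F_{p^a}$ for some odd $a$. Proposition 10 then gives the inequality of Theorem C.

There are infinitely many such $p$, so Conjecture I fails. Since $\mathrm{NP}^*(f\bmod\mathfrak p)\ge\mathrm{GNP}(\Delta,p)$, the conclusion of Conjecture II fails for every $f$ over $\overline{\mathbb Q}$ with this polytope. ∎
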